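\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Pj}{{\mathbb P}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\G}{{\mathbf G}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\lat}{{\mathfrak l}}
\newcommand{\Gbar}{\overline{G}}
\newcommand{\Gambar}{\overline{\Gamma}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\re}{Re}
\newcommand{\proof}{\noindent{\em Proof: }}
\newcommand{\qed}{\hspace{\fill}$\square$}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{case}{Case}
\newenvironment{remark}{\noindent\refstepcounter{theorem}{\bf Remark \arabic{theorem}} }{}

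\title{When are groups of power series expanders?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
\noindent
We show that a generating set of the Nottingham group over a finite
field of odd characteristic has a spectral gap if and only if two
random words in the generators are exponentially unlikely to be very
close.  The same argument proves super-approximation for the powers of
a fixed prime in characteristic $p$.  For instance, if $p\nmid m$ then
every finite subset of $\SL_m(\F_q[t])$ which topologically generates
an open subgroup of $\SL_m(\F_q[[t]])$ has a spectral gap.
\end{abstract}

Let $q$ be a power of the prime $p$.  The Nottingham group $\N$
consists of the series $x+a_1x^2+a_2x^3+\cdots$ with $a_i\in\F_q$,
multiplied by the rule $(fg)(x)=f(g(x))$.  The series which are
congruent to $x$ modulo $x^{k+1}$ form a normal subgroup $\N_k$, and the
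depth $D(f)$ is the supremum of the $k$ with $f\in\N_k$.  Thus
$D(gf^{-1})$ measures how close $f$ and $g$ are.  Keating \cite{kea}
determined how close $f^p$ and $g^p$ must be when $f$ and $g$ are close.
We ask how close two long words in a fixed set of generators can be, and
show that the answer decides whether the finite quotients of $\N$ are
expanders.  The argument also applies to the other basic family of
pro-$p$ groups built from power series, the congruence subgroups of
simple groups over $\F_q[[t]]$.  For generators with algebraic entries
it then gives an unconditional result.

Let $G$ be a profinite group and let $S$ be a finite set of topological
generators of $G$.  Let $\mu$ be the law of the element which is $1$
with probability $1/2$, and otherwise is $g^{\pm1}$ with $g\in S$ and
the sign chosen uniformly.  A random word of length $\ell$ is an element
whose law is the $\ell$th convolution power $\mu_\ell$ of $\mu$.  In a
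unitary representation of $G$ the operator $T=\sum_g\mu(g)g$ satisfies
$0\le T\le1$ and
\begin{equation} \label{energy}
\langle(1-T)v,v\rangle=\frac{1}{4|S|}\sum_{g\in S}\|gv-v\|^2.
\end{equation}
We say that $S$ has a spectral gap if the eigenvalues of $T$ on the
nontrivial continuous irreducible representations of $G$ are bounded
away from 1.  Equivalently, the Cayley graphs of the finite continuous
quotients of $G$ with respect to $S$ form a family of expanders (see
\cite{lub}).  We prove:

\begin{theorem} \label{main}
(a) Let $q$ be odd and let $S$ be a finite set of topological generators
of $\N$.  Then $S$ has a spectral gap if and only if there are $C,c>0$
such that for all large $\ell$, two independent random words $f,g$ of
length $\ell$ satisfy
\begin{equation} \label{dioph}
\Pr\left(D(gf^{-1})>C\ell\right)\le e^{-c\ell}.
\end{equation}
(b) Let $E$ be a global field of any characteristic and let $F$ be its
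completion at a nonarchimedean place.  Let $\G$ be a connected
absolutely almost simple group over $E$ whose adjoint representation is
absolutely irreducible.  Let $S\subset\G(E)$ be a finite set such that
the closure $\Gambar$ of $\Gamma=\langle S\rangle$ in $\G(F)$ is compact
and open.  Then $S$ has a spectral gap in $\Gambar$.
\end{theorem}

The hypothesis on the adjoint representation holds in characteristic 0.
In characteristic $p$ it holds for $\SL_m$ if $p\nmid m$, and for all
types other than $A$ if $p\ge5$.  The openness of $\Gambar$ is the usual
conclusion of strong approximation \cite{pink}.  Here are two concrete
forms of the theorem.

\begin{cor} \label{concrete}
(a) Let $q$ be odd and let $S$ be a finite set of topological generators
of $\N$.  Suppose that $\langle S\rangle$ is not amenable, and that the
depth of each of its nontrivial elements is at most a constant times its
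word length.  Then $S$ has a spectral gap.

\noindent
(b) Let $p\nmid m$, let $P\in\F_q[t]$ be irreducible, and let $S$ be a
finite subset of $\SL_m(\F_q[t])$.  Suppose that the groups $\Gamma_n$
generated by $S$ modulo $P^n$ have bounded index in
$\SL_m(\F_q[t]/P^n)$.  Then the Cayley graphs of the $\Gamma_n$ with
respect to $S$ form a family of expanders.
\end{cor}

\proof In (a) the event in (\ref{dioph}) forces $f=g$ once $C$ is large,
and this has exponentially small probability by Kesten's theorem
\cite{kes}.  In (b) the closure of $\langle S\rangle$ in the $P$-adic
completion of $\SL_m(\F_q[t])$ has finite index, so it is open.
\qed \medskip

For example, if $p$ is odd then Corollary~\ref{concrete}(b) applies to
the matrices
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$, which
topologically generate a Sylow pro-$p$ subgroup of $\SL_2(\F_p[[t]])$.

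For number fields Theorem~\ref{main}(b) goes back to Bourgain and
Gamburd \cite{bg2} and Salehi Golsefidy \cite{sg}, whose proofs rest on
sum-product theorems.  In characteristic $p$, Bradford \cite{br1} and
Longo and Salehi Golsefidy \cite{ls} proved expansion for certain
square-free moduli.  As far as we know, expansion modulo the powers of a
fixed prime was known in characteristic $p$ only where it can be
deduced from property (T) or from automorphic forms.  For arbitrary
generators of $\N$ or of these congruence subgroups, Bradford \cite{br2}
obtained gaps which decay like a power of $\log|G/G_n|$, where $G/G_n$
is the congruence quotient.  Theorem~\ref{main}(a) is an analog for $\N$
of the Diophantine criterion for ${\rm SU}(2)$ in \cite{bg3}, with a
condition which is necessary as well as sufficient.

In characteristic $p$ the $p$th power map multiplies depths by at least
$p$, and there are many closed subgroups of positive Hausdorff
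dimension, such as $\SL_m(\F_q[[u]])$ for any nonzero
$u\in t^2\F_q[[t]]$.  The method of Bourgain and Gamburd would need the
random walk to escape from all of them.  We avoid this by comparing
each representation of level $n$ with a permutation representation of
level about $n/2$.  Such comparisons were made by Burger \cite{bur} and by
Lindenstrauss and Varj\'u \cite{lv}, with the loss of a constant factor.
Our main observation is that the loss is exponentially small unless the
walk stays near an approximate subgroup with almost no elements of depth
between $n/2$ and $3n/4$.  Approximate subgroups of this special kind can
be excluded without a sum-product theorem.  We produce them by means of
the Balog--Szemer\'edi--Gowers theorem, following \cite{bg1}.
\medskip

\begin{remark}
We do not decide whether every generating set of $\N$ satisfies
(\ref{dioph}).  Nor do we treat $\N$ for even $q$, or $\SL_m$ for
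$p\mid m$.  The gap in Theorem~\ref{main}(b) may depend on the place.
\qed
\end{remark} \medskip

The first half of the proof is common to (a) and (b).  By a filtered
group we mean an infinite profinite group $G$ with open normal subgroups
$G=G_0=G_1\ge G_2\ge\cdots$ which have trivial intersection and satisfy
\begin{equation}
[G_i,G_j]\le G_{i+j},\qquad |G_i:G_{i+1}|\le Q
\end{equation}
for some constant $Q$.  Depth is defined as it is for $\N$.  We write
$a^g=g^{-1}ag$ and $[a,g]=a^{-1}a^g$.  For $b\ne1$ let $Z_s(b)$ be the
centralizer of $b$ modulo $G_{D(b)+s}$.  This is a subgroup of $G$ which
contains $G_s$.

Given $n\ge2$ we always put $r=\lfloor n/2\rfloor+1$, so that
$G_r/G_{n+1}$ is abelian.  We also put
\begin{equation}
W_n=\{a\in G:n/2<D(a)\le3n/4\}.
\end{equation}
We say that $G$ is mixing if there is $\kappa>0$ such that for all large
$n$, every character $\xi$ of $G_r/G_{n+1}$ which is nontrivial on $G_n$
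satisfies
\begin{equation} \label{mix}
\left|\int_G\xi(a^g)\,dg\right|\le e^{-\kappa n}
\qquad\text{for all }a\in W_n.
\end{equation}
Here $dg$ is the Haar probability measure.

Let $Z$ be an open subgroup of $G$.  Then $\mu_\ell(Z)$ is a diagonal
entry of $T^\ell$ on $\ell^2(G/Z)$, so it is a nonincreasing function
of $\ell$.  Since $\mu$ is symmetric and $(Zg)(Zg)^{-1}=Z$, we have
\begin{equation} \label{coset}
\mu_\ell(Zg)^2\le\mu_{2\ell}(Z)\le\mu_\ell(Z).
\end{equation}

The next lemma contains the induction on the level.

\begin{lemma} \label{flat}
Suppose that $G$ is mixing and that $S$ has no spectral gap.  Then for
every $\beta>0$ there are arbitrarily large $n$ for which some unitary
representation of $G/G_{n+1}$ contains a unit vector $u$ with
\begin{equation} \label{flatu}
\langle T^nu,u\rangle\ge e^{-\beta n},\qquad
|\langle au,u\rangle|\le e^{-\kappa n}\text{ for all }a\in W_n.
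\end{equation}
\end{lemma}

\proof Suppose that for some $\beta$ and all $n\ge n_0$ there is no such
$u$.  We may assume that (\ref{mix}) holds for $n\ge n_0$.  Let
$\delta_n$ be the least eigenvalue of $1-T$ on the nontrivial
irreducible representations of $G/G_{n+1}$, with $\delta_n=1$ if there
are none.  The sequence $(\delta_n)$ is positive and nonincreasing.

Let $n\ge n_0$, let $V$ be an irreducible representation of $G/G_{n+1}$
which is nontrivial on $G_n$, and let $v\in V$ be a unit vector with
$Tv=(1-\delta)v$.  By Clifford's theorem $V$ is the orthogonal sum of
eigenspaces $V_\xi$ for $G_r$, where $\xi$ runs over a single $G$-orbit
$\Omega$ of characters.  These characters are nontrivial on $G_n$.
Write $v=\sum_\xi f(\xi)u_\xi$, with $f(\xi)\ge0$ and $u_\xi$ a unit
vector in $V_\xi$.  Set
\begin{equation}
u=|\Omega|^{-1/2}\sum_{\xi\in\Omega}u_\xi,\qquad
\theta=\langle v,u\rangle=|\Omega|^{-1/2}\sum_{\xi\in\Omega}f(\xi).
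\end{equation}

We estimate $\delta$ in two ways.  First, $G$ permutes the spaces
$V_\xi$, so $\|gv-v\|\ge\|gf-f\|$, where $f$ is viewed as a unit vector
in $\ell^2(\Omega)$.  The group $G_r$ acts trivially on $\Omega$, and
the projection of $f$ onto the constants has norm $\theta$.  Hence
(\ref{energy}) gives
\begin{equation} \label{lossless}
\delta\ge\langle(1-T)f,f\rangle\ge\delta_{r-1}(1-\theta^2)
\ge\delta_{n-1}(1-\theta^2).
\end{equation}
Second, for $a\in G_r$ the number $\langle au,u\rangle$ is the average
of $\xi(a)$ over $\Omega$.  By (\ref{mix}) the vector $u$ satisfies the
second condition in (\ref{flatu}), so it fails the first.  Since
$T\ge0$ we get
\begin{equation}
(1-\delta)^n\theta^2\le\langle T^nu,u\rangle<e^{-\beta n}.
\end{equation}
Thus either $\delta\ge1-e^{-\beta/2}$ or $\theta^2\le e^{-\beta n/2}$.
Together with (\ref{lossless}) this shows that
\begin{equation}
\delta_n\ge\min\left\{1-e^{-\beta/2},\;
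(1-e^{-\beta n/2})\delta_{n-1}\right\}.
\end{equation}
Since $\prod_{n\ge1}(1-e^{-\beta n/2})>0$ we get $\inf\delta_n>0$,
contrary to the hypothesis on $S$. \qed \medskip

A $K$-approximate subgroup is a symmetric set $H$ containing 1 such that
$H^2$ is covered by at most $K$ left translates of $H$.  We use the
noncommutative Balog--Szemer\'edi--Gowers theorem in the following form,
which is proved in \cite[\S5]{tao}.

\begin{lemma} \label{bsg}
There is an absolute constant $A\ge1$ with the following property.  Let
$L\ge2$ and let $Y$ be a nonempty finite subset of a group such that
$y_1^{-1}y_2=y_3^{-1}y_4$ has at least $L^{-3}|Y|^3$ solutions in $Y$.
Then there are an $L^A$-approximate subgroup $H$ and an element $x$ with
$|H|\le L^A|Y|$ and $|Y\cap Hx|\ge L^{-A}|Y|$.
\end{lemma}

\begin{prop} \label{approx}
Suppose that $G$ is mixing and that $S$ has no spectral gap.  Let
$\epsilon>0$.  Then there are arbitrarily large $n$ for which
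$G/G_{n+1}$ contains a $K$-approximate subgroup $H$, with
$K=e^{\epsilon n}$, such that:

\noindent
(i) For every subgroup $Z\ge G_{n+1}$, the set $H$ meets at least
$K^{-1}\mu_n(Z)^{-1/2}$ right cosets of $Z$.

\noindent
(ii) The set $H^2\cap G_r$ meets at most $K$ cosets of
$G_{\lfloor3n/4\rfloor+1}$.
\end{prop}

\proof Choose $\epsilon_0>0$ with $\epsilon_0\le\kappa/3$ and
$\epsilon_0\le\epsilon/(4A+3)$.  Set
$k_0=\lceil(\log Q)/\epsilon_0\rceil$ and $\beta=\epsilon_0/5^{k_0+2}$.
Take a large $n$ and a vector $u$ as in Lemma~\ref{flat}.  We work in
$\Gbar=G/G_{n+1}$, which has order at most $Q^n$.  Put
$L=e^{\epsilon_0n}$ and $\phi(g)=\langle gu,u\rangle$.

Suppose that $\nu$ is a probability measure on $\Gbar$ with
$\re\sum_g\nu(g)\phi(g)\ge\eta>0$.  We claim that there is a nonempty
set $Y$ such that
\begin{equation} \label{level}
\re\phi(y)\ge\eta e^{-\beta n},\qquad
\nu(y)\ge\eta e^{-\beta n}/|Y|\qquad\text{for all }y\in Y.
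\end{equation}
Indeed, the set on which $\re\phi\ge\eta/2$ has measure at least
$\eta/2$.  List its elements $y_1,y_2,\dots$ in order of decreasing
measure.  Since $n$ is large we have
$2\sum_{j\le|\Gbar|}1/j\le e^{\beta n}$.  Hence
$\nu(y_j)\ge\eta e^{-\beta n}/j$ for some $j$, and we can take
$Y=\{y_1,\dots,y_j\}$.

Set $\eta_k=e^{-5^{k+1}\beta n}$.  We construct nonempty sets
$Y_0,Y_1,\dots$ such that
\begin{equation} \label{good}
\re\phi(y)\ge\eta_k,\qquad\mu_{2^kn}(y)\ge\eta_k/|Y_k|
\qquad\text{for all }y\in Y_k.
\end{equation}
To get $Y_0$ we apply the claim to $\mu_n$.  Given $Y_k$, let $\nu_k$ be
the law of $y^{-1}y'$, where $y,y'$ are independent and uniform in
$Y_k$.  By (\ref{good}) we have $\nu_k\le\eta_k^{-2}\mu_{2^{k+1}n}$ and
\begin{equation}
\sum_g\nu_k(g)\phi(g)=\Big\|\frac{1}{|Y_k|}\sum_{y\in Y_k}yu\Big\|^2
\ge\eta_k^2.
\end{equation}
Let $Y_{k+1}$ be the set given by the claim for $\nu_k$.  Since
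$\eta_k^4e^{-\beta n}\ge\eta_{k+1}$, it satisfies (\ref{good}) for
$k+1$.  In addition, $\nu_k\ge\eta_{k+1}/|Y_{k+1}|$ on $Y_{k+1}$.

Since $L^{k_0+1}>|\Gbar|$, there is $k\le k_0$ with
$|Y_{k+1}|\le L|Y_k|$.  Write $Y=Y_k$.  Our choice of $\beta$ gives
$\eta_k\ge\eta_{k+1}\ge1/L$, and therefore
\begin{equation}
\sum_g\nu_k(g)^2\ge\frac{\eta_{k+1}^2}{|Y_{k+1}|}\ge\frac{1}{L^3|Y|}.
\end{equation}
Thus Lemma~\ref{bsg} applies to $Y$.  Let $H$ and $x$ be as in that
lemma and set $Y'=Y\cap Hx$.  Then $H$ is a $K$-approximate subgroup,
and $\mu_{2^kn}(Hx)\ge L^{-A-1}\ge1/K$ by (\ref{good}).  By
(\ref{coset}) each right coset of $Z$ has $\mu_{2^kn}$-measure at most
$\mu_n(Z)^{1/2}$.  This proves (i).

To prove (ii), let $B\subset H^2\cap G_r$ contain one element from each
of the cosets in question.  The quotient of two distinct elements of $B$
lies in $W_n$.  Suppose that $z=b_iy_i$ for $1\le i\le M$, where the
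$b_i\in B$ are distinct and $y_i\in Y'$.  Then
$\re\langle zu,b_iu\rangle=\re\phi(y_i)\ge1/L$, so by (\ref{flatu}) we
have
\begin{equation}
M^2/L^2\le\Big\|\sum_{i=1}^Mb_iu\Big\|^2\le M+M^2e^{-\kappa n}.
\end{equation}
Since $e^{-\kappa n}\le L^{-3}$, this gives $M\le2L^2$.  But
$BY'\subset H^3x$, so
\begin{equation}
|B|\cdot L^{-A}|Y|\le|B|\,|Y'|\le2L^2|H^3|\le2L^{3A+2}|Y|.
\end{equation}
Hence $|B|\le2L^{4A+2}\le K$. \qed \medskip

We next show that the elements of $H$ which lie just before this gap in
its depths are nearly centralized by a large part of the random walk.

\begin{prop} \label{central}
Suppose that $G$ is mixing, that $S$ has no spectral gap, and that for
some $c>0$ we have $\mu_s(G_s)\le e^{-cs}$ for all large $s$.  Then
there is $0<\sigma\le1/4$ with the following property.  For each
$0<y<\sigma$ there is $0<\tau\le y\log Q$ such that for arbitrarily
large $n$, with $s=\lfloor\sigma n\rfloor$, there is a set
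$B\subset G_s\setminus\{1\}$ satisfying:

\noindent
(i) The depths of the elements of $B$ lie in an interval of length $yn$,
and take at least $\tau n/(2\log Q)$ different values.

\noindent
(ii) For all $b_1,b_2\in B$ we have
$\mu_n(Z_s(b_1)\cap Z_s(b_2))\ge e^{-5\tau n}$.
\end{prop}

\proof Apply Proposition~\ref{approx} with $\epsilon\to0$.  We get a
sequence of integers $n\to\infty$ and of $K$-approximate subgroups $H$,
with $K=e^{o(n)}$.  We identify $H$ with its preimage in $G$.  For
$0\le\alpha\le\beta\le1$ let $M_j(\alpha,\beta)$ be the number of cosets
of $G_{\lceil\beta n\rceil}$ which meet
$H^j\cap G_{\lceil\alpha n\rceil}$.

The set $H^j$ is covered by $K^{j-1}$ left translates of $H$.  The
intersection of such a translate with a subgroup $Z$ lies in a left
translate of $H^2\cap Z$.  Hence $M_2\le M_j\le K^{j-1}M_2$ for $j\ge2$.
For $\alpha\le\beta\le\gamma$ we also have
\begin{equation}
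M_2(\alpha,\gamma)\le M_2(\alpha,\beta)M_4(\beta,\gamma),\qquad
M_2(\alpha,\beta)M_2(\beta,\gamma)\le M_4(\alpha,\gamma),
\end{equation}
and $M_2(\alpha,\beta)\le Q^{(\beta-\alpha)n+1}$.  After passing to a
subsequence we may assume that the monotone functions
$n^{-1}\log M_2(0,\beta)$ converge pointwise to a function $\Phi(\beta)$.
Then $\Phi$ is nondecreasing, with $\Phi(0)=0$ and Lipschitz constant at
most $\log Q$, and for each fixed $j\ge2$ we have
\begin{equation} \label{profile}
M_j(\alpha,\beta)=e^{(\Phi(\beta)-\Phi(\alpha)+o(1))n}.
\end{equation}

Proposition~\ref{approx}(ii) implies that $\Phi(1/2)=\Phi(3/4)$.
Proposition~\ref{approx}(i), applied to $Z=G_{\lceil n/2\rceil}$, implies
that $\Phi(1/2)\ge c/4$.  Let $\alpha$ be the least number with
$\Phi(\alpha)=\Phi(3/4)$, so that $0<\alpha\le1/2$.  Put
$\sigma=\alpha/2$.  Given $0<y<\sigma$, put
\begin{equation}
\tau=\Phi(\alpha)-\Phi(\alpha-y),\qquad
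B=\{b\in H^4:(\alpha-y)n\le D(b)<\alpha n\}.
\end{equation}
Then $0<\tau\le y\log Q$ and $B\subset G_s$.

If two elements of $H^2\cap G_{\lceil(\alpha-y)n\rceil}$ are incongruent
modulo $G_{\lceil\alpha n\rceil}$ then their quotient lies in $B$.  So
if the depth takes $k$ values on $B$ then
$M_2(\alpha-y,\alpha)\le Q^k$.  By (\ref{profile}) this proves (i) for
large $n$.

Let $b_1,b_2\in B$ and set $Z=Z_s(b_1)\cap Z_s(b_2)$.  For $h\in H$ both
$b_1^h$ and $b_2^h$ lie in $H^6\cap G_{\lceil(\alpha-y)n\rceil}$.
Therefore, modulo $G_{\lceil3n/4\rceil}$, the pair $(b_1^h,b_2^h)$ takes
at most $M_6(\alpha-y,3/4)^2=e^{(2\tau+o(1))n}$ values.  Since
$D(b_i)+s<3n/4$, this pair determines the coset $Zh$.  By
Proposition~\ref{approx}(i) we get $\mu_n(Z)\ge e^{-(4\tau+o(1))n}$,
which proves (ii) for large $n$. \qed \medskip

We now apply these results to the Nottingham group, with $q$ odd.  The
series $g-f$ has $x$-adic valuation $D(gf^{-1})+1$.  If
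$f=x+ax^{i+1}+\cdots$ and $g=x+bx^{j+1}+\cdots$, then comparing
$f(g(x))$ with $g(f(x))$ gives the familiar formula (see \cite{cam})
\begin{equation} \label{comm}
[f,g]=x+(i-j)abx^{i+j+1}+\cdots.
\end{equation}
In particular $\N$ is a filtered group with $Q=q$.

\begin{lemma} \label{Nmix}
The group $\N$ is mixing.
\end{lemma}

\proof Let $\xi$ be as in (\ref{mix}) and write
$\phi(a)=\int\xi(a^g)\,dg$.  Suppose first that $a$ has depth $m$, where
$n/2<m<n$ and $2m\not\equiv n\pmod p$.  By (\ref{comm}) there is $h$ of
depth $n-m$ such that $\xi([a,h])\ne1$.  Since $[a,h]$ is central modulo
$\N_{n+1}$, we have $\phi(a)=\phi(a^h)=\xi([a,h])\phi(a)$.  Hence
$\phi(a)=0$.

It remains to treat $a\in W_n$ whose depth $m$ satisfies
$2m\equiv n\pmod p$.  Since $p\ge3$ there is a residue $\rho$ modulo $p$
which is different from 0 and $m$.  Let $R$ be the set of polynomials
$x+\sum_jc_jx^{j+1}$ with $c_j\in\F_q$, where $j$ runs over the integers
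with $1\le j<n/4$ and $j\equiv\rho\pmod p$.  For distinct $h_1,h_2\in R$
the depth of $h_2h_1^{-1}$ is one of these integers $j$.  The element
$(a^{h_1})^{-1}a^{h_2}$ is conjugate to $[a,h_2h_1^{-1}]$, which has depth
$m+j<n$ by (\ref{comm}).  Since $2(m+j)\not\equiv n\pmod p$, the first
paragraph shows that $\phi$ vanishes on this element.  Therefore the
functions $g\mapsto\xi(a^{hg})$, for $h\in R$, are orthonormal.  Each of
them has integral $\phi(a)$, so Bessel's inequality gives
$|\phi(a)|^2\le1/|R|\le q^{2-n/(4p)}$. \qed

\begin{lemma} \label{two}
Let $b_1,b_2$ be nontrivial elements of $\N_s$, and let $P$ be a power of
$p$ such that $D(b_1)\not\equiv D(b_2)\pmod P$.  Then
$Z_s(b_1)\cap Z_s(b_2)$ is covered by at most $P$ cosets of
$\N_{\lceil s/P\rceil}$.
\end{lemma}

\proof Write $b_i=x+Y_i(x)$ and assume that $D(b_1)>D(b_2)$.  We have
$b_i(g)=g+Y_i(g)$ and $g(b_i)\equiv g+g'Y_i\pmod{Y_i^2}$.  Hence every
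$g\in Z_s(b_i)$ satisfies $Y_i(g)/(g'Y_i)\equiv1\pmod{x^s}$.

Write $D(b_1)-D(b_2)=kP_0$, where $p\nmid k$ and $P_0<P$ is a power of
$p$.  Then $Y_1/Y_2$ is a constant times $U^k$ for some series
$U=x^{P_0}+\cdots$.  If $g\in Z_s(b_1)\cap Z_s(b_2)$ then
$(U(g)/U)^k\equiv1\pmod{x^s}$, and hence
$U(g)\equiv U\pmod{x^{P_0+s}}$.  By the Weierstrass preparation theorem
over $\F_q[[x]]$, the series $U(X)-U(x)$ is a unit times a monic
polynomial in $X$ of degree $P_0$.  So for one of the $P_0$ roots
$\omega$ of this polynomial, $g-\omega$ has valuation at least $1+s/P_0$.
Any two $g$ which belong to the same root are congruent modulo
$\N_{\lceil s/P\rceil}$. \qed

\begin{case} \label{case1}
Part (a) of Theorem~\ref{main} holds.
\end{case}

\proof The law of $gf^{-1}$ is $\mu_{2\ell}$.  If $S$ has a spectral gap
then there is $\lambda<1$ such that
$\mu_{2\ell}(\N_{\ell+1})\le q^{-\ell}+\lambda^{2\ell}$.  This gives
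(\ref{dioph}) with $C=1$.

Conversely, assume (\ref{dioph}), where we may take $C\ge2$.  Given a
large $s$, put $\ell=\lfloor(s-1)/C\rfloor$.  Then
$\mu_s(\N_s)\le\mu_{2\ell}(\N_s)\le e^{-c\ell}$.  After decreasing $c$ we
therefore have $\mu_s(\N_s)\le e^{-cs}$ for all large $s$.

Suppose that $S$ has no spectral gap.  By Lemma~\ref{Nmix} we may apply
Proposition~\ref{central}.  Fix $y$ and the corresponding $\tau$, and let
$P$ be the least power of $p$ which is at least $4y(\log q)/\tau$.  Since
$\tau\le y\log q$, we have $P\le4py(\log q)/\tau$.  An interval of length
$yn$ contains at most $\tau n/(4\log q)+1$ integers from each residue
class modulo $P$.  So for large $n$ there are $b_1,b_2\in B$ whose depths
are incongruent modulo $P$.  Using Lemma~\ref{two} and (\ref{coset}) we
get
\begin{equation}
e^{-5\tau n}\le\mu_n(Z_s(b_1)\cap Z_s(b_2))
\le P\mu_n(\N_{\lceil s/P\rceil})^{1/2}\le Pe^{-cs/(2P)}.
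\end{equation}
Letting $n\to\infty$ gives
\begin{equation}
5\tau\ge\frac{c\sigma}{2P}\ge\frac{c\sigma\tau}{8py\log q}.
\end{equation}
Hence $y\ge c\sigma/(40p\log q)$.  This is a contradiction, because $y$
can be taken arbitrarily small. \qed \medskip

We turn to Theorem~\ref{main}(b).  Let $\OO$ be the valuation ring of
$F$, let $t$ be a uniformizer, and normalize the absolute value by
$|t|=|\OO/t\OO|^{-1}$.  Let $\g$ be the Lie algebra of $\G$ over $E$ and
put $d=\dim\g$.  The $F$-analytic group $\Gambar$ has an open subgroup
$G$ which is standard \cite[Part II, Ch.\,IV, \S\S8--9]{ser}.  This means
that there is an $\OO$-lattice $\lat\subset\g\otimes F$ such that $G$ is
the set $t\lat$, with multiplication given by a formal group law over
$\OO$.

The subgroups $G_k=t^k\lat$ make $G$ a filtered group, and its Haar
measure is the additive one.  For $k\le j\le2k$ the quotient $G_k/G_j$
is the additive group $t^k\lat/t^j\lat$, on which $G$ acts through $\Ad$.
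The entries of $\Ad(g)$ are power series over $\OO$ in the coordinates
of $g$, and for $X\in\lat$ we have
\begin{equation} \label{Ad}
\Ad(t^kX)\equiv1+t^k\ad X\pmod{t^{2k}}.
\end{equation}

The group $\Gamma\cap G$ has finite index in $\Gamma$, so it is finitely
generated, and it is dense in $G$.  Suppose that its generators have a
spectral gap in $G$.  Then a sequence of almost $\Gamma$-invariant unit
vectors in $L^2(\Gambar)$ approaches the finite-dimensional space of
$G$-invariant functions.  A subsequence therefore converges to a
$\Gamma$-invariant function, which is constant.  So $S$ has a spectral
gap in $\Gambar$.  Thus we may assume from now on that $\Gambar=G$.
Since $G$ is open in $\G(F)$, the group $\Gamma$ is Zariski dense in
$\G$.

\begin{lemma} \label{Gmix}
The group $G$ is mixing.
\end{lemma}

\proof Let $\psi$ be a character of $F$ which is trivial on $\OO$ but
not on $t^{-1}\OO$.  A character as in (\ref{mix}) has the form
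$\xi(X)=\psi(t^{-n-1}\lambda(X))$, with $\lambda$ a primitive element of
the dual lattice of $\lat$.  Write $a\in W_n$ as $t^mY$ with $Y\in\lat$
primitive.  Set $k=n+1-m>n/4$ and $j=\lceil k/2\rceil$.  We must bound
\begin{equation}
I=\int_G\psi\left(t^{-k}\lambda(\Ad(g)Y)\right)dg.
\end{equation}
Let $X_1,\dots,X_d$ be a basis of $\lat$ and put
$\phi_i(g)=\lambda([X_i,\Ad(g)Y])$.  By (\ref{Ad}) the integral over the
coset $G_jg$ vanishes unless $\phi_i(g)\in t^{k-j}\OO$ for all $i$.  So
for each $i$ the number $|I|$ is at most the measure of the set on which
$|\phi_i|\le|t|^{k-j}$.

Since $\Ad$ is absolutely irreducible, the vectors $\Ad(g)Y$ span
$\g\otimes F$, and $[\g,\g]=\g$.  Hence some $\phi_i$ is not identically
zero.  In the coordinates $x_1,\dots,x_d\in\OO$ of $g/t$ it is a power
series whose coefficients tend to 0.  Write $\phi_i=t^e\phi$, where the
reduction of $\phi$ modulo $t$ is a nonzero polynomial $\overline\phi$.
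The data $(i,e,\overline\phi)$ remain valid when $\lambda$ and $Y$ are
changed modulo $t^{e+1}$.  By compactness we may choose these data from
a finite list which does not depend on $n$.

A suitable substitution $x_h\mapsto x_h+x_d^{\,m_h}$ $(h<d)$ preserves
measure and turns $\overline\phi$ into a constant times a monic
polynomial in $x_d$, of degree $M$ say.  By Weierstrass preparation
\cite[\S5.2]{bgr}, $\phi$ is then a unit times a monic polynomial in
$x_d$ of degree $M$.  Where such a polynomial has absolute value at most
$\eta<1$, the point $x_d$ is within $\eta^{1/M}$ of one of its roots.  So
the set on which $|\phi|\le\eta$ has measure at most $M\eta^{1/M}$, and
it is empty if $M=0$.  Taking $\eta=|t|^{k-j-e}$ gives (\ref{mix}).
\qed \medskip

The last lemma is where we use the fact that $S$ is defined over a
global field.  It combines the height argument of \cite{bg1,bg2} with
Furstenberg's argument on invariant measures \cite{fur}.

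\begin{lemma} \label{escape}
There is $c>0$ such that $\mu_s(Z_s(b))\le e^{-cs}$ for all large $s$
and all nontrivial $b\in G_s$.
\end{lemma}

\proof Let $\X$ be the disjoint union of the Grassmannians of nonzero
proper subspaces of $\g$ and the projective space of
$\End(\g)/E$, where $E$ stands for the scalars.  Then $\G$ has no fixed
point on $\X$ over any extension of $E$.  For the Grassmannians this is
the hypothesis on $\Ad$.  If the line through a class $z+E$ were fixed,
then since $\G$ has no nontrivial homomorphism to the multiplicative or
additive group, $z$ would commute with $\Ad(\G)$ and would be a scalar.

We first show that $T$ has norm $\rho<1$ on $\ell^2(\X(E))$.  The
infinite finitely generated group $\Gamma$ is discrete in a product of
groups $\G(E_w)$ over finitely many places $w$, so it is unbounded at
some place $w$.  If $\rho=1$ then there are almost invariant unit vectors
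in $\ell^2(\X(E))$.  Their squared absolute values are probability
measures on the compact space $\X(E_w)$, and a weak limit $\nu$ of these
is $\Gamma$-invariant.

Embed a component of $\X$ which has positive measure equivariantly in a
projective space, and restrict $\nu$ to it.  Let $\Pj(U)$ be a linear
subspace of least dimension with $\nu(\Pj(U))>0$.  Its distinct
translates under $\Gamma$ have equal measures and meet in null sets, so
there are finitely many of them.  As $\Gamma$ is Zariski dense and $\G$
is connected, $U$ is stable under $\G$.  Since $\X$ has no fixed point,
the homomorphism $\G\to\PGL(U)$ is nontrivial.  Hence it is finite, and
the image of $\Gamma$ is unbounded.  So there are $\gamma_i\in\Gamma$
which, after scaling, converge in $\End(U)$ to a nonzero singular map
$\gamma$.  The subspace $\Pj(\ker\gamma)$ is null, and outside it the
$\gamma_i$ converge pointwise to a map into $\Pj(\gamma U)$.  Therefore
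$\nu(\Pj(\gamma U))=\nu(\Pj(U))$, which contradicts the choice of $U$.
Thus $\rho<1$.

Let $\Lambda$ be a subgroup of $\Gamma$ such that $\Ad(\Lambda)$ does not
span $\End(\g)$ over $E$.  By the density theorem, $\Lambda$ either
preserves a nonzero proper subspace of $\g$ or commutes with a nonscalar
endomorphism.  In either case it fixes a point of $\X(E)$, and so
\begin{equation} \label{proper}
\mu_\ell(\Lambda)\le\rho^\ell\qquad\text{for all }\ell.
\end{equation}

Now write $b=t^mY$ with $m\ge s$ and $Y$ primitive.  Then $Z_s(b)$
consists of the $g$ with $\Ad(g)Y\equiv Y\pmod{t^s\lat}$.  Let
$\ell\ge1$, and let $\Lambda$ be generated by the elements of
$\Gamma\cap Z_s(b)$ of word length at most $\ell$.  Suppose that
$\Ad(\Lambda)$ spans $\End(\g)$.  Then $\End(\g)$ has a basis
$\Ad(\gamma_1),\dots,\Ad(\gamma_{d^2})$ with $\gamma_i\in\Lambda$ of word
length at most $d^2\ell$.  Its determinant with respect to a fixed basis
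is a nonzero element of $E$.  This element is integral outside a fixed
finite set of places, and has absolute value $e^{O(\ell)}$ or less at the
places in that set.  By the product formula its $t$-adic valuation is at
most $O(\ell)$.  Hence there is a positive integer $C$, depending only on
$S$ and $\lat$, such that the $\OO$-span of the $\Ad(\gamma_i)$ contains
$t^{C\ell}\End(\lat)$.  Applying this to $Y$ gives
\begin{equation}
t^{C\ell}\lat\subset\OO Y+t^s\lat.
\end{equation}
Since $d\ge2$, this forces $C\ell\ge s$.

So if $\ell=\lfloor(s-1)/C\rfloor$ then $\Ad(\Lambda)$ does not span
$\End(\g)$.  By (\ref{proper}) we get
$\mu_s(Z_s(b))\le\mu_\ell(Z_s(b))=\mu_\ell(\Lambda)\le\rho^\ell$, and the
lemma follows. \qed

\begin{case} \label{case2}
Part (b) of Theorem~\ref{main} holds.
\end{case}

\proof Suppose that $S$ has no spectral gap.  Since $G_s\le Z_s(b)$,
Lemma~\ref{escape} gives $\mu_s(G_s)\le e^{-cs}$ for large $s$.  By
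Lemma~\ref{Gmix} we may therefore apply Proposition~\ref{central}.
Taking $b_1=b_2=b$ for any $b\in B$, we get
\begin{equation}
e^{-5\tau n}\le\mu_n(Z_s(b))\le\mu_s(Z_s(b))\le e^{-cs}.
\end{equation}
Letting $n\to\infty$ gives $c\sigma\le5\tau\le5y\log Q$.  This is false
when $y$ is small. \qed \medskip

Cases \ref{case1} and \ref{case2} together complete the proof of
Theorem~\ref{main}.

\begin{thebibliography}{99}

\bibitem{bgr} S. Bosch, U. G\"untzer, and R. Remmert,
{\em Non-Archimedean Analysis}, Springer, Berlin, 1984.

\bibitem{bg1} J. Bourgain and A. Gamburd, Uniform expansion bounds for
Cayley graphs of $\SL_2(\F_p)$, Ann.\ of Math.\ {\bf 167} (2008),
625--642.

\bibitem{bg2} J. Bourgain and A. Gamburd, Expansion and random walks in
$\SL_d(\Z/p^n\Z)$, I and II, J. Eur.\ Math.\ Soc.\ {\bf 10} (2008),
987--1011, and {\bf 11} (2009), 1057--1103.

\bibitem{bg3} J. Bourgain and A. Gamburd, On the spectral gap for
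finitely-generated subgroups of ${\rm SU}(2)$, Invent.\ Math.\ {\bf 171}
(2008), 83--121.

\bibitem{br1} H. Bradford, Expansion, random walks and sieving in
$\SL_2(\F_p[t])$, Israel J. Math.\ {\bf 215} (2016), 559--582.

\bibitem{br2} H. Bradford, New uniform diameter bounds in pro-$p$ groups,
arXiv:1410.3007.

\bibitem{bur} M. Burger, Kazhdan constants for $\SL(3,\Z)$, J. Reine
Angew.\ Math.\ {\bf 413} (1991), 36--67.

\bibitem{cam} R. Camina, The Nottingham group, in {\em New Horizons in
Pro-$p$ Groups}, Progr.\ Math.\ 184, Birkh\"auser, Boston, 2000,
205--221.

\bibitem{fur} H. Furstenberg, A note on Borel's density theorem, Proc.\
Amer.\ Math.\ Soc.\ {\bf 55} (1976), 209--212.

\bibitem{kea} K. Keating, How close are $p$th powers in the Nottingham
group?, arXiv:math/0207273.

\bibitem{kes} H. Kesten, Full Banach mean values on countable groups,
Math.\ Scand.\ {\bf 7} (1959), 146--156.

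\bibitem{lv} E. Lindenstrauss and P. Varj\'u, Spectral gap in the group
of affine transformations over prime fields, Ann.\ Fac.\ Sci.\ Toulouse
Math.\ {\bf 25} (2016), 969--993.

\bibitem{ls} B. Longo and A. Salehi Golsefidy, Toward
super-approximation in positive characteristic, J. London Math.\ Soc.\
{\bf 105} (2022).

\bibitem{lub} A. Lubotzky, Expander graphs in pure and applied
mathematics, Bull.\ Amer.\ Math.\ Soc.\ {\bf 49} (2012), 113--162.

\bibitem{pink} R. Pink, Strong approximation for Zariski dense subgroups
over arbitrary global fields, Comment.\ Math.\ Helv.\ {\bf 75} (2000),
608--643.

\bibitem{sg} A. Salehi Golsefidy, Super-approximation, I: $p$-adic
semisimple case, arXiv:1602.00403.

\bibitem{ser} J.-P. Serre, {\em Lie Algebras and Lie Groups}, Lecture
Notes in Math.\ 1500, Springer, Berlin, 1992.

\bibitem{tao} T. Tao, Product set estimates for non-commutative groups,
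Combinatorica {\bf 28} (2008), 547--594.

\end{thebibliography}

\end{document}
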